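\documentclass[12pt,leqno]{article}

\usepackage{amsfonts,amsmath,amssymb}

\def\rr{{\mathbb R}}
\def\cc{{\mathbb C}}
\def\zz{{\mathbb Z}}
\def\FF{{\mathbb F}}
\def\calo{{\mathcal O}}
\def\cala{{\mathcal A}}
\def\calc{{\mathcal C}}
\def\cali{{\mathcal I}}
\def\calk{{\mathcal K}}
\def\calm{{\mathcal M}}
\def\calp{{\mathcal P}}
\def\calt{{\mathcal T}}
\def\calv{{\mathcal V}}
\def\calx{{\mathcal X}}
\def\pp{\partial}
\def\na{\nabla}
\def\vf{\varphi}
\def\wh{\widehat}
\def\ov{\overline}
\def\Res{{\rm Re}\,}
\def\Ims{{\rm Im}\,}
\def\dv{{\rm div}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\pf{\noindent{\bf Proof.} }
\def\epf{\hfill$\Box$\medskip}

\begin{document}

\title{The Kupka--Smale property of Navier--Stokes equations with a generic steady force}
\author{Claude}
\date{Autonomous unpublished manuscript}
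\maketitle

\begin{abstract}
We prove that, for a generic time-independent body force, the Navier--Stokes system with no-slip condition on a bounded domain $\calo\subset\rr^d$, $d=2,3$, has the Kupka--Smale property: all equilibria and periodic orbits are hyperbolic, and their stable and unstable manifolds intersect transversally. The domain, the viscosity and the nonlinearity are kept fixed. We construct feedback controllers dual to the adjoint modes which are responsible for a degeneracy, and we show that rapidly oscillating steady forces reproduce these controllers to every order of perturbation theory.
\end{abstract}

\section{Introduction}

Let $\calo\subset\rr^d$, $d=2,3$, be a bounded connected open set with smooth boundary, and let $\nu>0$. We study the autonomous system
\begin{equation}\label{e1.1}
\begin{array}{ll}
\pp_tu-\nu\Delta u+(u\cdot\na)u+\na p=f(x)&\mbox{in }\calo,\\[1mm]
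\na\cdot u=0&\mbox{in }\calo,\\[1mm]
u=0&\mbox{on }\pp\calo.
\end{array}
\end{equation}
By the theorem of Kupka \cite{K} and Smale \cite{S}, a generic vector field on a compact manifold has only hyperbolic equilibria and periodic orbits, and the orbits which connect them are transversal. We ask whether this is true for \eqref{e1.1} when only the steady force $f$ may be varied. Theorem \ref{t1} gives an affirmative answer. In particular, for $d=2$ and generic $f$, there are only finitely many periodic orbits with period below any given bound.

The first result in this direction is due to Foias and Temam \cite{FT}: for generic $f$, the equilibria of \eqref{e1.1} are nondegenerate and finite in number. Saut and Temam \cite{ST} obtained the analogue for generic boundary values. To our knowledge, the corresponding questions for periodic and connecting orbits have remained open. For scalar parabolic equations much more is known; see \cite{BP}, \cite{JR1} and the survey \cite{JR2}. The closest work is that of Brunovsk\'y, Joly and Raugel \cite{BJR}, who prove generic transversality of connecting orbits in any dimension and leave open the generic hyperbolicity of periodic orbits. In these papers the parameter is the nonlinearity itself. Other work on the dynamics of fluid equations concerns particular forces, for instance chaos \cite{C}, \cite{V}, or linearization at rest \cite{LLS}.

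The difficulty is that steady forces form a very small class of perturbations. A degenerate periodic or connecting orbit carries a nonzero solution $\psi(t,x)$ of the adjoint linearized equation. To first order, a steady perturbation of $f$ detects only the time integral of $\psi$, and there is no evident reason for this integral to be nonzero. So the hypothesis of the Sard--Smale transversality theorem is not available.

One step of our proof parallels the feedback design of Barbu \cite{B}. There one takes the finitely many unstable adjoint modes and assumes that their normal derivatives on the wall are linearly independent. Inversion of their Gram matrix then gives controllers each of which acts on one of these modes only. We state the independence of the adjoint modes of a degenerate orbit in the same dual form. Our controllers are the local stresses
\begin{equation}\label{e1.2}
X(u)=\pp_e\big(a(x)\,P(u,\pp_eu,\dots,\pp_e^Ku)\big)\,e,
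\end{equation}
where $e$ is a unit vector, $a\in C_0^\infty(\calo)$ and $P$ is a polynomial. The rates of strain $e\cdot\pp_e\psi$ take the place of the normal derivatives, and here the required independence can be proved (Theorem \ref{t2}).

It then remains to dispense with the feedback. We show that a degeneracy which persists for a nonmeager set of forces cannot be detected by the controllers \eqref{e1.2} either (Theorem \ref{t3}). The reason is that the Reynolds stress of a steadily forced small-scale flow depends on the large-scale velocity. This is the anisotropic kinetic alpha effect of Frisch, She and Sulem \cite{FSS}. It supplies a linear feedback, and repeated averaging supplies all the others. The successive enlargement of a space of controls is modelled on the saturation method of Agrachev and Sarychev \cite{AS}. The symmetric product which appears in it is familiar from vibrational control \cite{Bu}, although our oscillations are in space and not in time.

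Section 2 contains the statements and Section 3 the proofs. Section 4 gives an application to flows in plane domains. The symbols $H^k(\calo)$, $H_0^1(\calo)$ and $C_0^\infty(\calo)$ have their usual meaning, and $e_1,\dots,e_d$ is an orthonormal basis of $\rr^d$ which we are free to choose.

\section{The main result}

\subsection{Notation}

After rescaling $u$, $t$ and $f$, we take $\nu=1$. Let $H$ be the space of solenoidal fields in $(L^2(\calo))^d$ which are tangent to $\pp\calo$, let $\Pi$ be the Leray projector, and let $V=H\cap(H_0^1(\calo))^d$. We put
$$A=-\Pi\Delta,\quad D(A)=V\cap(H^2(\calo))^d,\quad B(u,w)=\Pi(u\cdot\na)w,$$
$$\cala(u)w=Aw+B(u,w)+B(w,u).$$
All solutions are strong solutions. The force belongs to a space $\FF$, which is either $(H^k(\calo))^d$ for some integer $k\ge0$, or $(C^\infty(\ov\calo))^d$. In each case $\FF$ is separable and complete, and polynomial fields are dense in it.

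An equilibrium $u$ is {\it hyperbolic} if $\cala(u)$ has no eigenvalue on the imaginary axis. The {\it multipliers} of a periodic solution $u$ are the nonzero eigenvalues of the period map of
\begin{equation}\label{e2.1}
w'+\cala(u(t))w=0.
\end{equation}
A nonconstant periodic orbit is {\it hyperbolic} if $1$ is an algebraically simple multiplier and no other multiplier has modulus one. Equilibria and periodic orbits are called {\it critical elements}.

A {\it connecting orbit} is a solution on $\rr$ which is not a critical element and which tends in $V$ to hyperbolic critical elements $\gamma_\pm$ as $t\to\pm\infty$. The case $\gamma_-=\gamma_+$ is allowed. Let $E^u$ and $E^s$ consist of the values $w(0)$ of the solutions of \eqref{e2.1} which are bounded in $V$ on $(-\infty,0]$ and on $[0,\infty)$, respectively. These are the tangent spaces at $u(0)$ to the unstable manifold of $\gamma_-$ and to the stable manifold of $\gamma_+$. The orbit is {\it transversal} if $E^u+E^s=V$ for every choice of the time origin.

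We use the following standard properties of semilinear parabolic equations with polynomial nonlinearity (see \cite{H}, Chapters 3, 5, 7 and 8). Solutions are analytic in time. A hyperbolic critical element has a neighborhood which contains no other complete orbit, and convergence to it is exponential, with an asymptotic phase. A linear periodic equation with no multiplier on the unit circle has an exponential dichotomy.

\subsection{The main genericity result}

\begin{theorem}\label{t1}
Let $d=2,3$. There is a residual subset of $\FF$ such that, for every $f$ in this subset,
\begin{itemize}
\item[\rm(i)] all equilibria of \eqref{e1.1} are hyperbolic;
\item[\rm(ii)] all periodic orbits of \eqref{e1.1} are hyperbolic;
\item[\rm(iii)] all connecting orbits of \eqref{e1.1} are transversal.
\end{itemize}
\end{theorem}

\subsection{Six Fredholm problems}

To treat the three assertions together, we rescale time and consider
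\begin{eqnarray}
\kappa u'+Au+B(u,u)&=&\Pi f,\label{e2.2}\\
\kappa\vf'+\cala(u)\vf&=&i\theta\vf,\label{e2.3}
\end{eqnarray}
where $\kappa>0$ and $\theta\in\rr$, in the following settings.
\begin{itemize}
\item[(I)] The unknown is a steady solution $u$ of \eqref{e2.2}.
\item[(II)] The unknowns are $u$ as in (I), a number $\theta\ne0$, and a steady complex solution $\vf\ne0$ of \eqref{e2.3}.
\item[(III)] The unknowns are $\kappa$ and a solution $u$ of \eqref{e2.2} of least period $1$.
\item[(IV)] The unknowns are $u,\kappa$ as in (III), a number $\theta\notin\pi\kappa\zz$, and a complex $1$-periodic solution $\vf\ne0$ of \eqref{e2.3}.
\item[(V)] The unknowns are $u,\kappa$ as in (III) and a real solution $\vf\ne0$ of \eqref{e2.3} with $\theta=0$ and $\vf(t+1)=-\vf(t)$.
\item[(VI)] Fix $\delta\in\{1,\frac12,\frac13,\dots\}$ and smooth functions $\beta_\pm(t)\ge0$ with $\beta_-+\beta_+=1$ and $\beta_\pm=1$ for $\pm t\ge1$. The unknown is a reparametrized connecting orbit
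\begin{equation}\label{e2.4}
u=\beta_-u_-+\beta_+u_++\frac{w}{\cosh\delta t},
\end{equation}
which solves \eqref{e2.2} with $\kappa=\kappa_-\beta_-+\kappa_+\beta_+$. Each limit $u_\pm$ is either a hyperbolic equilibrium, and then $\kappa_\pm=1$, or a hyperbolic periodic solution of least period $1$, and then $\kappa_\pm$ is a further unknown. Apart from the trivial multiplier of a periodic orbit, the multipliers of $u_\pm$ over the period $1$ have modulus outside $[e^{-\delta},e^\delta]$.
\end{itemize}
Thus (VI) stands for countably many problems, according to $\delta$ and the types of the two limits.

For a Hilbert space $E$, let $\calt^k(E)$ be $E$ itself in (I), (II), and the space of periodic or antiperiodic functions in $H^k_{\rm loc}(\rr;E)$ in (III)--(V). In (VI), let it be the space of functions \eqref{e2.4} with $u_\pm\in H^k(\rr/\zz;E)$ and $w\in H^k(\rr;E)$. We seek $u,\vf$ in $\calt^1(H)\cap\calt^0(D(A))$ and read the equations in $\calt^0(H)$. A complex $\vf$ is regarded as a pair of real fields. Each problem then takes the form
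\begin{equation}\label{e2.5}
\Phi(z)=\wh f,\qquad\wh f=(\Pi f,0),
\end{equation}
where $\Phi:Z\to Y$ is a continuous polynomial map between separable real Hilbert spaces. The second component is absent if there is no $\vf$. By a {\it solution} we mean one which also satisfies the side conditions in (I)--(VI). These conditions define a relatively open subset of the set of pairs $(z,f)$ satisfying \eqref{e2.5}.

At a solution, $D\Phi(z)$ is a Fredholm operator. In (I)--(V), the operator $\kappa\pp_t+A$ is invertible and the other terms are compact, so the index equals the number of scalar unknowns. In (VI), $D\Phi(z)$ is triangular with respect to the splitting \eqref{e2.4}. The blocks acting on the limits are of the preceding kind. The block acting on $w$ is asymptotic, as $t\to\pm\infty$, to periodic operators with no multiplier on the unit circle. These are invertible on $\rr$, and patching their inverses gives an inverse modulo compact operators.

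A solution is called {\it singular} if $D\Phi(z)$ is not onto. An element of $Z$ or $Y$ is called {\it smooth} if its field components belong to $\calt^k((H^k(\calo))^d)$ for all $k$. Since there is no initial time, no compatibility conditions occur. Differentiation in $t$ and the regularity theory of the Stokes system therefore show the following. If $f$ is smooth, then every solution $z$ is smooth, and $\zeta\in Z$ is smooth whenever $D\Phi(z)\zeta$ is, with the corresponding estimates.

\subsection{Dual feedback controllers}

A map of the form \eqref{e1.2} will be called a {\it directional feedback}. If $X(u)$ is added to the force, the right-hand side of \eqref{e2.5} is increased by
$$\wh X(z)=(\Pi X(u),\ \Pi DX(u)\vf).$$
This is a smooth element of $Y$ whenever $z$ is smooth.

\begin{theorem}\label{t2}
Let $z$ solve one of the problems {\rm(I)--(VI)} with a polynomial force. Let $\Lambda_1,\dots,\Lambda_N$ be a basis of the annihilator of the range of $D\Phi(z)$. Then there are finite sums $X_1,\dots,X_N$ of directional feedbacks such that
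\begin{equation}\label{e2.6}
\Lambda_i(\wh X_j(z))=\delta_{ij},\qquad i,j=1,\dots,N.
\end{equation}
\end{theorem}

\begin{theorem}\label{t3}
Assume that one of the problems {\rm(I)--(VI)} has a singular solution for a nonmeager set of forces in $\FF$. Then it has a singular solution $z_0$, with a polynomial force, such that $\wh X(z_0)$ belongs to the range of $D\Phi(z_0)$ for every directional feedback $X$.
\end{theorem}

\section{Proofs}

\subsection{Proof of Theorem \ref{t1}}

The conclusion of Theorem \ref{t3} contradicts \eqref{e2.6}. Hence, for $f$ outside a meager set, none of our countably many problems has a singular solution. Fix such an $f$.

In (II), (IV) and (V), the index of $D\Phi$ is $1$, $2$ and $1$, respectively. Multiplication of $\vf$ by scalars and translation in time give kernels of dimension at least $2$, $3$ and $2$. Every solution of these three problems would thus be singular, and so there is none. This excludes nonzero imaginary eigenvalues at equilibria, and multipliers of modulus one other than $1$ at periodic orbits.

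In (I) the index is $0$, so $0$ is not an eigenvalue. In (III) the index is $1$, so the kernel is spanned by $(u',0)$. Hence the multiplier $1$ is geometrically simple. If the linearized equation had a solution with $w(t+1)=w(t)+u'(t)$, then $(w-tu',\kappa)$ would belong to the kernel. So this multiplier is algebraically simple, and (i), (ii) follow.

A connecting orbit, with any choice of time origin, gives a solution of (VI) for small $\delta$. Put $L=\kappa\pp_t+\cala(u)$ and let $w_0\in V$. Choose $w\in H^1(0,\infty;H)\cap L^2(0,\infty;D(A))$ with bounded support and $w(0)=w_0$. Let $h=Lw$ for $t>0$ and $h=0$ for $t<0$. Since $D\Phi$ is onto, $h$ has a preimage. Passing to the limits $t\to\pm\infty$ and using the description of the kernel in (III), we see that the $\kappa_\pm$-components of this preimage vanish. Therefore $Lv=h$ for some $v$ bounded in $V$ on $\rr$, and
$$w_0=v(0)-(v-w)(0)\in E^u+E^s.$$
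This proves (iii).\epf

\subsection{Proof of Theorem \ref{t2}}

\begin{lemma}\label{l1}
If $f$ is a polynomial, then $u$, $\vf$ and $u_\pm$, written in the original time variable, are real analytic in $\rr\times\calo$.
\end{lemma}

\pf The argument is classical; compare \cite{M}. Locally in $t$, the fields extend holomorphically to complex times. By Stokes regularity, the extensions take values in every $(H^k(\calo))^d$. A holomorphic function is harmonic in $(\Res t,\Ims t)$. We may therefore replace $\Delta$ by the Laplacian in $(\Res t,\Ims t,x)$ in the vorticity equation, in the identity $-\Delta u={\rm curl}\,{\rm curl}\,u$, and in their linearizations. Then $(u,{\rm curl}\,u,\vf,{\rm curl}\,\vf)$ is a smooth solution of a semilinear elliptic system with polynomial right-hand side. Such solutions are analytic \cite{Mo}.\epf

The main point is the following independence property:
\begin{equation}\label{e3.1}
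\begin{array}{l}
\mbox{if $\Lambda\in Y^*$ annihilates the range of $D\Phi(z)$ and $\Lambda(\wh X(z))=0$}\\
\mbox{for all directional feedbacks $X$, then $\Lambda=0$.}
\end{array}
\end{equation}
Assume this for the moment. Then there are directional feedbacks $F_1,\dots,F_n$ for which the vectors $b_i=(\Lambda_i(\wh F_k(z)))_{k=1}^n$, $i=1,\dots,N$, are linearly independent. As in \cite{B}, let $\|\alpha_{ij}\|$ be the inverse of their Gram matrix $\|b_i\cdot b_j\|$. The controllers
$$X_j=\sum_{i=1}^N\alpha_{ij}\sum_{k=1}^n(b_i)_kF_k$$
satisfy \eqref{e2.6}.

To prove \eqref{e3.1}, we write
$$\Lambda(h_1,h_2)=\iint\big(\psi\cdot h_1+\Res(\chi\cdot h_2)\big)\,dx\,dt.$$
Here $\chi=0$ if there is no $\vf$, $\chi$ is real in (V), and there is no time integral in (I), (II). In (VI), this formula represents $\Lambda$ on the functions with zero limits. The field $\chi$ solves the adjoint of \eqref{e2.3}, and $\psi$ solves the adjoint linearized equation with a source bilinear in $\vf,\chi$. Hence both are $C^\infty$ and vanish on $\pp\calo$.

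It suffices to show that $\psi=\chi=0$. In (VI), $\Lambda$ then depends only on the two limits, and it vanishes because the linearized problems for the hyperbolic limits are onto. In turn, it suffices to show that the symmetric gradients of $\psi$ and $\chi$ vanish, since a rigid motion which is zero on $\pp\calo$ is zero.

\medskip\noindent{\it Step 1. Localization in time.} Consider (III)--(VI). Fix $t_0$ and put $w=u'(t_0)$, so that $w\ne0$. Let $\calk$ be the closure of the orbit of $u$; it is compact in $(C^\infty(\ov\calo))^d$. Take $x_0\in\calo$ such that $w(x_0)\ne0$ and such that $u_\pm(\cdot,x_0)$ is nonconstant for each limit which is a periodic orbit. By Lemma \ref{l1}, these points form an open dense set.

By analyticity in time, there are at most countably many $v\in\calk\setminus\{u(t_0)\}$ with $v(x_0)=u(t_0,x_0)$. For each of them, $v-u(t_0)$ has a nonzero homogeneous Taylor term at $x_0$. Choose a unit vector $e$ at which none of these terms vanishes. Almost every $e$ will do. Put
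$$Jv=(v,\pp_ev,\dots,\pp_e^Kv).$$
Every $v\in\calk\setminus\{u(t_0)\}$ satisfies $Jv(x_0)\ne Ju(t_0,x_0)$ for some $K$. Near $u(t_0)$, the set $\calk$ is an arc of the orbit, which $v\mapsto v(x_0)$ embeds in $\rr^d$. By compactness, for all large $K$ there is a neighborhood $U$ of $Ju(t_0,x_0)$ which is visited only during a short time interval $I$ around $t_0$ (modulo the period), and along an embedded arc.

The map $P\mapsto\wh X(z)\in Y$ is continuous for the $C^2$ norm on a large ball. Hence $\Lambda(\wh X(z))=0$ also for $P\in C_0^\infty(U)$. We integrate by parts and let $a$ concentrate at $x_0$. This gives
\begin{equation}\label{e3.2}
\int_I\Big[(e\cdot\pp_e\psi)P(Ju)+\Res\big((e\cdot\pp_e\chi)\,\na P(Ju)\cdot J\vf\big)\Big](t,x_0)\,dt=0.
\end{equation}
In (I), (II), the integrand itself vanishes, for all $x_0$, $e$ and $P$.

\medskip\noindent{\it Step 2. $\chi=0$.} Let $q(y)=y\cdot(y\cdot\na)\chi(t_0,x_0)$, a complex quadratic form in $y\in\rr^d$. We must show that $q=0$.

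In (II), we take $P$ affine with $P(Ju(x_0))=0$. By analyticity, we obtain $\Res[q(y)\vf(x_0+y)]=0$ for small $y$. The fields $\Res\vf,\Ims\vf$ are linearly independent because $\theta\ne0$. So if $q\ne0$, then $\Res q$ and $\Ims q$ are independent, and letting $y\to0$ along rays gives $\vf(x_0)=0$. The set of $x_0$ where $q\ne0$ is open and $\vf$ is analytic, so this set is empty.

In (IV), (V), we write $\vf$ for $\vf(t_0)$. Let $n$ be any real vector orthogonal to $Jw(x_0)$, and extend it to a normal field along the arc. We can choose $P$ which vanishes on the arc and whose gradient there is this normal field times a bump function concentrated near $t_0$. Then \eqref{e3.2} gives $\Res[q(e)\,n\cdot J\vf(x_0)]=0$. Thus $\Res[q(e)J\vf(x_0)]$ is a multiple of $Jw(x_0)$. The undifferentiated component shows that the factor is $\Res[q(e)c(x_0)]$, where $c=\vf\cdot w/|w|^2$. Since $K$ is arbitrarily large and the admissible $e$ are dense, Lemma \ref{l1} yields
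\begin{equation}\label{e3.3}
\Res\big[q(y)\,(\vf-c(x_0)w)(x_0+y)\big]=0\quad\mbox{for all small }y.
\end{equation}

In (V), everything is real, and $\vf,w$ are independent because they belong to the multipliers $-1$ and $1$. Hence $q=0$.

In (IV), the fields $\vf,\ov\vf,w$ belong to three distinct multipliers. So $\Res\vf$, $\Ims\vf$, $w$ are linearly independent on every open subset of $\calo$. Suppose that $q\ne0$ for all $x_0$ in a ball of admissible points. By \eqref{e3.3}, $\Res q$ and $\Ims q$ are independent, and letting $y\to0$ gives $\vf=cw$ in the ball. Since $\vf$ and $w$ are solenoidal, we get
\begin{equation}\label{e3.4}
w\cdot\na c=0,\qquad\Res\big[q(y)(c(x_0+y)-c(x_0))\big]=0.
\end{equation}
By the independence just noted, $c$ maps no open set into a real line of $\cc$.

If the real rank of $Dc$ were at most one in the ball, then near a point of rank one the image of $c$ would coincide with that of a generic segment through this point. The latter image lies in a line by \eqref{e3.4}, which is impossible. So $Dc$ has rank two in a smaller ball. For $d=2$, this contradicts $w\cdot\na c=0$.

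For $d=3$, it follows from \eqref{e3.4} that $c(x_0+y)-c(x_0)$ and $Dc(x_0)y$ lie on a common real line when $q(y)\ne0$. By continuity,
$$\Ims\big[\,\ov{Dc(x_0)y}\ (c(x_0+y)-c(x_0))\big]=0\quad\mbox{for all small }y.$$
We differentiate at $y=sw(x_0)$, where $Dc(x_0)y=0$. Since $Dc(x_0)$ is onto, we find $c(x_0+sw(x_0))=c(x_0)$. Thus the level curves of $c$, which are the streamlines of $w$, are straight. Let $p(\sigma_1,\sigma_2)$ parametrize a small disc transversal to $w$, and put $\Gamma=p+sw(p)$. Since $\dv w=0$, the flux density $\det(\pp_{\sigma_1}\Gamma,\pp_{\sigma_2}\Gamma,w(\Gamma))$ is nonzero and independent of $s$ for small $s$. By analyticity, it keeps this value until the line reaches $\pp\calo$. But $w=0$ there, a contradiction.

Hence $q=0$ on a dense set of points $x_0$, for every $t_0$, and so $\chi=0$.

\medskip\noindent{\it Step 3. $\psi=0$.} In \eqref{e3.2}, $P(Ju(t,x_0))$ can be any bump function concentrated near $t_0$. In (I), (II), we take $P=1$. We obtain $e\cdot\pp_e\psi(t_0,x_0)=0$ for a dense set of $(x_0,e)$. Therefore $\psi=0$.\epf

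\subsection{Proof of Theorem \ref{t3}: reduction to formal series}

The set of singular solutions $(z,f)$ is a separable metric space. Hence it contains a point $(z_*,f_*)$ all of whose neighborhoods in this set have nonmeager projection on $\FF$.

Choose a linear map $\ell:Z\to\rr^n$ which is an isomorphism on the kernel of $D\Phi(z_*)$. We take as its components scalar unknowns and integrals against smooth test fields with compact support. Choose also an injective linear map $\iota:\rr^N\to Y$ whose range consists of smooth elements and complements the range of $D\Phi(z_*)$. Near $(z_*,f_*)$, the system
\begin{equation}\label{e3.5}
\Phi(z)=\wh f+\iota g,\qquad\ell z=\xi
\end{equation}
has an invertible linearization in $(z,g)$. It defines real analytic functions $z(\xi,f)$, $g(\xi,f)$ of $(\xi,f)\in\rr^n\times(L^2(\calo))^d$. The singular solutions correspond to the set
$$\Sigma=\{(\xi,f):\ f\in\FF,\ g=0,\ \pp_\xi g\mbox{ is not onto}\}.$$
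The next lemma is a variant of the usual stratification of analytic sets.

\begin{lemma}\label{l2}
There are a nonempty open set $O\subset\FF$, an analytic function $\xi(f)$ on $O$, and an $\rr^n$-valued polynomial $\Theta$ in $\xi$ and finitely many $\pp_\xi^\alpha g$, such that for all $f\in O$,
$$(\xi(f),f)\in\Sigma,\qquad\Theta=0\ \mbox{ and }\ \det\pp_\xi\Theta\ne0\ \mbox{ at }(\xi(f),f).$$
Here $\pp_\xi\Theta$ is the derivative of the composite function.
\end{lemma}

\pf Let $\cali$ be the countable ring generated by the components of all $\pp_\xi^\alpha g$, $|\alpha|\ge0$. The set $\Sigma$ is the zero set of finitely many elements of $\cali$. For $h\in\cali^r$, put
$$M_h=\{h=0,\ {\rm rank}\,\pp_\xi h=r\}.$$
Choose $r\ge0$ maximal such that $\Sigma\cap M_h$ has nonmeager projection for some $h\in\cali^r$. We cover $M_h$ by countably many boxes. In each of them, $\xi=(\xi',\xi'')$ with $\det\pp_{\xi'}h\ne0$, and $M_h$ is an analytic graph $\xi'=\lambda(\xi'',f)$, with $\xi''$ in a ball of center $\xi''_0$. We restrict to a box for which the projection is still nonmeager.

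Let $D_j$ be differentiation with respect to $\xi''_j$ at constant $h$, multiplied by $\det\pp_{\xi'}h$. By Cramer's rule, $D_j\cali\subset\cali$. For $k\in\cali$, the points of $\Sigma\cap M_h$ where $k=0$ and $D_jk\ne0$ lie in $\Sigma\cap M_{(h,k)}$. By the maximality of $r$, they have meager projection. We discard these countably many sets.

At each remaining point, all iterated $D_j$-derivatives of the functions defining $\Sigma$ vanish. By analyticity, $(\lambda(\xi'',f),\xi'',f)\in\Sigma$ for the corresponding $f$ and all $\xi''$ in the ball. Thus the set of $f$ for which $(\lambda(\xi''_0,f),\xi''_0,f)\in\Sigma$ is nonmeager. It is also relatively closed, so it contains a nonempty open set $O$. We take $\Theta=(h,\xi''-\xi''_0)$.\epf

Fix a polynomial $f_0\in O$ and put $\xi_0=\xi(f_0)$, $z_0=z(\xi_0,f_0)$. This is a smooth singular solution.

By a {\it feedback} we now mean an expression $X(u)=h+\dv S(u)$. Here $h\in(C^\infty(\ov\calo))^d$ is a steady force, and the {\it stress} $S$ is a symmetric matrix whose entries are polynomials in $u$ and its space derivatives, with coefficients in $C_0^\infty(\calo)$. Complex coefficients are allowed. We identify two feedbacks if $\Pi X(u)$ is the same for all solenoidal $u$, and we refer to $\dv S$ simply as $S$. In particular, a scalar multiple of the identity matrix is the zero feedback.

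A {\it family} is a polynomial $\calx(s)$ in finitely many variables, with feedback coefficients and $\calx(0)=0$. We complexify $Z$, $Y$ and consider
\begin{equation}\label{e3.6}
\Phi(z)=\wh f_0+\wh{\calx(s)}(z)+\iota g,\qquad\ell z=\xi.
\end{equation}
This system has a unique solution $(z,g)$ in formal power series of $(\xi-\xi_0,s)$ with smooth coefficients and constant term $(z_0,0)$. Indeed, each coefficient is obtained from those of lower degree by inverting the linearization of \eqref{e3.5} at $z_0$. No convergence is claimed or needed, so the differential order of $\calx$ is immaterial.

We insert this series $g(\xi,s)$ into $\Theta$. The equation $\Theta=0$ then has a unique formal solution $\xi(s)$ with $\xi(0)=\xi_0$. We define
$$\rho[\calx](s)=g(\xi(s),s).$$
This construction commutes with substitutions in $s$. Moreover, each coefficient of $\rho[\calx]$ is a fixed polynomial in finitely many coefficients of $g$.

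A complex vector space $\calv$ of feedbacks is called {\it neutral} if $\rho[\calx]=0$ for all families with coefficients in $\calv$. It is enough to check this for linear families. Subspaces and increasing unions of neutral spaces are neutral. The steady forces form a neutral space: for $\calx=\sum s_ih_i$ with real $h_i$, $\rho[\calx]$ is the Taylor series of $g(\xi(f),f)$ at $f=f_0+\calx(s)$, and this vanishes by Lemma \ref{l2}.

If $X$ belongs to a neutral space, then $\Phi(z)=\wh f_0+s\wh X(z)$ has a formal solution $z_0+sz_1+\cdots$, and so $\wh X(z_0)=D\Phi(z_0)z_1$. Since the basis is arbitrary, Theorem \ref{t3} is a consequence of the following lemma.

\begin{lemma}\label{l3}
The stresses $a(x)P(u,\pp_1u,\dots,\pp_1^Ku)\,e_1\otimes e_1$, with arbitrary $a\in C_0^\infty(\calo)$, $K\ge0$ and polynomial $P$, span a neutral space.
\end{lemma}

\subsection{Averaging of oscillating feedbacks}

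Let $k_1,\dots,k_p$ be nonzero vectors with sum zero, where either $p=2$, or $p=3$ and the vectors are not parallel. We introduce variables $\sigma_1,\dots,\sigma_p$ and put $\tau=\sigma_1\cdots\sigma_p$ and $k_\alpha=\sum\alpha_jk_j$. Then $k_\alpha=0$ exactly when $\sigma^\alpha$ is a power of $\tau$.

Let $m$ be a large parameter. We consider families $\calx^m(s,\sigma)$ such that $\calx^m(s,0)$ is independent of $m$ and, for $\alpha\ne0$, the coefficient of $s^\beta\sigma^\alpha$ is $e^{imk_\alpha\cdot x}$ times a Laurent polynomial in $m$. The coefficients of the latter are differential polynomials in $u$, compactly supported in $\calo$.

We look for a corrector
$$W=\sum_{k_\alpha\ne0}\sum_\beta s^\beta\sigma^\alpha e^{imk_\alpha\cdot x}W_{\alpha\beta}(v).$$
Each amplitude $W_{\alpha\beta}$ is a formal series in decreasing powers of $m$. Its coefficients are polynomials in a field $v$ and its space and time derivatives, compactly supported in $\calo$. We require
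\begin{equation}\label{e3.7}
\begin{array}{c}
\pp_tW-\Delta W+\dv(v\otimes W+W\otimes v)+\na\pi\\[1mm]
=\big\{\calx^m(v+W)-\dv(W\otimes W)\big\}_{\rm osc},\qquad\dv W=0,
\end{array}
\end{equation}
where ``osc'' denotes the terms with $k_\alpha\ne0$. On such terms, $-\Delta$ equals $m^2|k_\alpha|^2+O(m)$. So $\Delta^{-1}$ and the projector $I-\na\Delta^{-1}\dv$ are defined as formal series of differential operators. The other terms on the left of \eqref{e3.7} have lower order in $m$, and the right-hand side involves only amplitudes of lower degree in $(s,\sigma)$. Hence \eqref{e3.7} determines $W$ uniquely.

The terms with $k_\alpha=0$ form the {\it averaged family}
\begin{equation}\label{e3.8}
\ov\calx^{\,m}(v)=\big\{\calx^m(v+W)-\dv(W\otimes W)\big\}_{\rm mean}.
\end{equation}
All orders in $m$ and all limits below are understood separately for each coefficient in $(s,\sigma)$.

\begin{lemma}\label{l4}
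If $\ov\calx^{\,m}=\ov\calx+O(1/m)$ for a family $\ov\calx$ independent of $m$, then $\rho[\calx^m]\to\rho[\ov\calx]$ as $m\to\infty$.
\end{lemma}

\pf We work up to a fixed degree in $(\xi-\xi_0,s,\sigma)$. The field $W$ is the divergence of the antisymmetric matrix $\Delta^{-1}(\pp_jW_i-\pp_iW_j)$. We truncate this matrix, $\pi$ and $\ov\calx^{\,m}$ at a high power of $1/m$. The truncated $W$ is then solenoidal and compactly supported in $\calo$.

Let $(v,\phi)$ be the field components of the formal solution of \eqref{e3.6} for the truncated averaged family. Time derivatives in this family and in $W$ are read as $\kappa\pp_t$ on $v$ and as $\kappa\pp_t-i\theta$ on $\phi$. The coefficients of this solution are polynomials in $1/m$ with smooth coefficients, and their limits give the solution for $\ov\calx$.

Put $u=v+W(v)$ and $\vf=\phi+DW(v)\phi$, and keep the same scalar unknowns and the same $g$. We use \eqref{e3.7}, \eqref{e3.8} and their linearizations in $v$. They show that the first equation of \eqref{e3.6} for $\calx^m$ holds with an error $O(m^{-L})$ in any prescribed smooth norm. Here $L$ is as large as we wish, provided that the truncation is made far enough. The error in $\ell z=\xi$ is $O(m^{-\infty})$, by integration by parts in $x$.

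Now compare this approximate solution with the exact formal solution for $\calx^m$. The coefficients of both grow at most like powers of $m$ in each smooth norm, with exponents independent of the truncation. Each step of the recursion loses finitely many derivatives and finitely many powers of $m$. By induction on the degree, the difference is therefore $O(m^{C-L})$, with $C$ independent of $L$. So the coefficients of $g$ converge, and hence so do those of $\rho$.\epf

We shall apply the lemma through the following rule.

\medskip\noindent{\bf(R)} {\it Let $\calv$ be a maximal neutral subspace of a space $\calc$ of feedbacks, and let $X\in\calc$. Suppose that, for every linear family $\calx(s)$ in $\calv$, there are families $\calx^m$ in $\calv$ with $\ov\calx^{\,m}=\calx(s)+\tau X+O(1/m)$. Then $X\in\calv$.}

\medskip\noindent Indeed, Lemma \ref{l4} gives $\rho[\calx(s)+\tau X]=0$, so $\calv+\cc X$ is neutral. Every neutral subspace of $\calc$ lies in a maximal one, by Zorn's lemma.

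\subsection{Proof of Lemma \ref{l3}}

Below, $a,b,c,a_j$ denote arbitrary functions in $C_0^\infty(\calo)$. When we take $b=1$ or $b=x_1$, we mean that this holds near the support of $a$.

\medskip\noindent{\it Step 1. Three steady waves.} Let $\calc_1$ be spanned by the steady forces and by the stresses which are linear in $u$ and contain no derivatives. Let $\calv_1$ be a maximal neutral subspace of $\calc_1$ containing the steady forces.

Take three nonparallel vectors $k_j$ in the plane of $e_1,e_2$, with sum zero. Let $\perp$ denote rotation by $\pi/2$ in this plane, and put $\vartheta_j=k_j/|k_j|^2$ and $\mu=k_1^\perp\cdot k_2\ne0$. To a linear family $\calx(s)$ in $\calv_1$ we add the steady forces
$$m^3\sum_{j=1}^3\sigma_j\,e^{imk_j\cdot x}a_j|k_j|^2k_j^\perp.$$
On the wave vector $mk$, the left side of \eqref{e3.7} acts as $m^2|k|^2+imk\cdot v-2imk\cdot\na+O(1)$. By induction on the degree, each amplitude is $mW^0+W^1+O(1/m)$, with $W^0$ independent of $v$ and $W^1$ affine in $v$. Each factor $s_i$ lowers the order by one.

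In the next two formulas, we omit terms $O(1)$ which are independent of $v$, and all terms $O(1/m)$. The amplitude of $\sigma_j$ is
$$mA_jk_j^\perp,\qquad A_j=a_j(1-i\vartheta_j\cdot v/m).$$
Since $(k_2-k_1)\cdot k_3=|k_1|^2-|k_2|^2$, the amplitude of $\sigma_1\sigma_2$ is
$$-im\mu A_1A_2\,\frac{|k_1|^2-|k_2|^2}{|k_3|^4}\,(1+i\vartheta_3\cdot v/m)\,k_3^\perp,$$
and the other two are obtained by cyclic permutation. Consequently, the coefficient of $\tau$ in the mean stress $-W\otimes W$ is the sum of a steady term, a term $O(1)$, and $2m\mu a_1a_2a_3\,S(v)$, where
\begin{equation}\label{e3.9}
S(v)=\sum_{\rm cyclic}\frac{|k_1|^2-|k_2|^2}{|k_3|^4}\,\big((\vartheta_1+\vartheta_2)\cdot v\big)\,k_3^\perp\otimes k_3^\perp.
\end{equation}
The coefficients of $\tau^n$, $n\ge2$, are steady terms of order $m^2$ plus $O(m)$.

We replace $\sigma_3$ by $\sigma_3/m$ and subtract from the family the finitely many steady mean terms which do not tend to zero. This subtraction does not change $W$. By (R), $aS(u)\in\calv_1$.

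Put $\tilde u=u_1e_1+u_2e_2$, $I_2=e_1\otimes e_1+e_2\otimes e_2$, and
$$R_j(u)=e_j\otimes\tilde u+\tilde u\otimes e_j,\qquad j=1,2.$$
For the triples $(1,1),(1,-1),(-2,0)$ and $(1,2),(1,-2),(-2,0)$, formula \eqref{e3.9} gives, respectively,
$$S=\tfrac12u_2I_2,\qquad S=\tfrac2{125}(3R_2-8u_2I_2).$$
Hence $au_2I_2$ and $aR_2$ belong to $\calv_1$, for every choice of the basis. Exchanging $e_1$ and $e_2$, we also get $aR_1\in\calv_1$.

\medskip\noindent{\it Step 2. All linear stresses.} To a linear family in $\calv_1$ we now add the stresses
$$m\sigma_1e^{imx_2}aR_1(u)+m\sigma_2e^{-imx_2}bR_2(u).$$
All amplitudes are $O(1)$, and each factor $s_i$ lowers the order by one. To leading order, the amplitudes of $\sigma_1$ and $\sigma_2$ are $iav_2e_1$ and $-ibv_1e_1$. The new mean stress is $O(m)$, and its coefficient of $\tau$ is
$$imab\big(v_2R_2(e_1)-v_1R_1(e_1)\big)+O(1)=imab\big(R_1(v)-4v_1e_1\otimes e_1\big)+O(1).$$
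We replace $\sigma_2$ by $\sigma_2/m$. Then (R) gives $au_1e_1\otimes e_1\in\calv_1$, for every choice of the basis.

Modulo the identity matrix, $u_1e_1\otimes e_1=-u_1e_2\otimes e_2$ if $d=2$, and $u_2I_2=-u_2e_3\otimes e_3$ if $d=3$. Thus $a(u\cdot e')\,e\otimes e\in\calv_1$, both for $e'=e$ and for $e'\perp e$. It follows that $\calv_1=\calc_1$.

\medskip\noindent{\it Step 3. Tangential stresses.} Call a stress $S$ {\it tangential} if $Se_2=0$ and if $S$ contains no $x_2$-derivatives of $u$. Let $\calx(s)$ be a linear family of tangential stresses. We add to it
\begin{equation}\label{e3.10}
m^2\sigma_1e^{imx_2}F(u)+m^2\sigma_2e^{-imx_2}G(u),
\end{equation}
where $F,G$ are tangential.

No derivative in these feedbacks falls on the phase $mx_2$. By induction, all amplitudes are therefore $O(1)$, whatever the differential orders of $F,G,\calx$. Moreover, $W_2=O(1/m)$ because $\dv W=0$. Thus the terms $\dv(W\otimes W)$ and $\calx(s)(v+W)$ are $O(1)$. They do not affect the first two orders of $W$, or the orders $m^2$ and $m$ of the mean stress.

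Let $W^+$ and $W^-$ be the amplitudes of $\sigma_1$ and $\sigma_2$. From \eqref{e3.7},
\begin{equation}\label{e3.11}
W^+=\dv F+\frac im\Big[(2\pp_2-v_2)\,\dv F+(\dv\dv F)\,e_2\Big]+O(m^{-2}),
\end{equation}
where $F=F(v)$. For $W^-$, replace $F$ by $G$ and $i$ by $-i$. The new mean stress is $O(m^2)$, and its coefficient of $\tau$ is
\begin{equation}\label{e3.12}
m^2\big(DF(v)W^-+DG(v)W^+\big)+O(1).
\end{equation}
After replacing $\sigma_2$ by $\sigma_2/m^2$, we obtain the limit $\calx(s)+\tau\langle F:G\rangle$, where
\begin{equation}\label{e3.13}
\langle F:G\rangle=DF(u)\,\dv G(u)+DG(u)\,\dv F(u).
\end{equation}

Let $\calv_2$ be a maximal neutral space of tangential stresses which contains the tangential stresses of $\calc_1$. Let $\calp_2$ be the set of tangential $F$ such that $h(x_2)F\in\calv_2$ for all smooth $h$. We have $\langle hF:G\rangle=h\langle F:G\rangle$. So, by (R), the space $\calp_2$ is closed under the product \eqref{e3.13}.

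From now on, a scalar expression $P$ stands for the stress $Pe_1\otimes e_1$. If $P$ does not involve $u_1$ or its derivatives, then $\langle au_1:bP\rangle=a\pp_1(bP)$. We also have
$$\langle au_1:b\pp_1^ku_1\rangle=a\pp_1(b\pp_1^ku_1)+b\pp_1^{k+1}(au_1)$$
and, if $d=3$,
$$\langle au_1:bu_3(e_1\otimes e_3+e_3\otimes e_1)\rangle=a\pp_3(bu_3).$$
By induction on $k$, the space $\calp_2$ contains
\begin{equation}\label{e3.14}
a\pp_1^ku_1,\qquad a\pp_1^ku_2,\qquad a\pp_1^k\pp_3u_3\ \ (\mbox{if }d=3),\qquad k\ge0.
\end{equation}

\medskip\noindent{\it Step 4. A quadratic stress.} We take $F=au_1$, $G=bu_2$ in \eqref{e3.10} and add the term $-m^2\tau\,a\pp_1(bu_2)$. This term lies in $\calv_2$ and cancels the order $m^2$ in \eqref{e3.12}.

We claim that no other term of order $m^2$ occurs in the mean stress. Both terms of the family which contain $\sigma_2$ depend on $W$ only through $W_2=O(1/m)$, and $F$ is linear. Hence the order $m^0$ of $W$, and with it the order $m^2$ of the mean stress, has degree at most one in $\sigma_2$. So it contains no $\tau^n$ with $n\ge2$, which proves the claim.

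We may thus replace $\sigma_2$ by $\sigma_2/m$. By \eqref{e3.11}, \eqref{e3.12} and (R),
$$b\,\pp_1^2(au_1)-a(2\pp_2-u_2)\pp_1(bu_2)\in\calv_2.$$
Since $\dv u=0$, the linear terms here are combinations of those in \eqref{e3.14}. Therefore $au_2\pp_1(bu_2)\in\calv_2$. We use the pairs $(a,x_1)$ and $(ax_1,1)$ in place of $(a,b)$ and subtract. This gives $au_2^2\,e_1\otimes e_1\in\calv_2$. If $d=3$, the same argument gives $au_2^2\,e_3\otimes e_3\in\calv_2$.

Now $e_2\otimes e_2=-\sum_{j\ne2}e_j\otimes e_j$ modulo the identity matrix. So $\calv_2$ contains $au_2^2\,e_2\otimes e_2$ and all $au_j\,e_2\otimes e_2$. Exchanging $e_1$ and $e_2$, we conclude that the stresses
\begin{equation}\label{e3.15}
aP\,e_1\otimes e_1,\qquad P\in\{1,u_1,\dots,u_d,u_1^2\},
\end{equation}
span a neutral space.

\medskip\noindent{\it Step 5. All polynomials.} Let $\calc_3$ be the span of the stresses in Lemma \ref{l3}. Let $\calv_3$ be a maximal neutral subspace of $\calc_3$ which contains \eqref{e3.15}. Let $\calp_3$ be the set of scalar expressions $F$ in $\calc_3$ with $h(x_2)F\in\calv_3$ for all smooth $h$. The elements of $\calc_3$ are tangential, and $\calc_3$ is closed under \eqref{e3.13}. By Step 3 and (R), so is $\calp_3$.

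In particular, $\calp_3$ is invariant under the operators $T_aF=\langle au_1:F\rangle$. We write $T_a=L_a+Q_a$, where
$$L_aF=a\pp_1F,\qquad Q_aF=DF(u)\big(\pp_1(au_1)e_1\big).$$
The derivation $Q_a$ commutes with $\pp_1$ and with multiplication by functions of $x$, hence with $L_b$. For $c=a\pp_1b-b\pp_1a$, we have $[L_a,L_b]=L_c$. We also have $[Q_a,Q_b]=-Q_c$, as is seen by applying both sides to $u_1$. Therefore
$$[T_a,T_b]+T_c=2L_c.$$
The pairs $(a,x_1)$ and $(ax_1,1)$ give two functions $c$ which differ by $2a$. Hence
\begin{equation}\label{e3.16}
c\,\pp_1\calp_3\subset\calp_3\quad\mbox{for every }c\in C_0^\infty(\calo).
\end{equation}

Let $\calm$ be the space of constant coefficient polynomials $F$ in the variables $\pp_1^ku_j$ such that $cF\in\calp_3$ for all $c$. It contains $1$, all $u_j$, and $u_1^2$. By \eqref{e3.16}, it is invariant under $\pp_1$.

Let $F,G\in\calm$, where $G$ contains no derivatives, and let $b$ be a polynomial in $x_1$. We insert cutoffs equal to one near the support of $c$ and use \eqref{e3.16}. This gives
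$$c\,\pp_1\langle G:bF\rangle=c\Big(b''\,\frac{\pp G}{\pp u_1}\,F+b'E_1+bE_0\Big)\in\calp_3,$$
where $E_0,E_1$ are constant coefficient polynomials independent of $b$ and $c$. Taking successively $b=1$, $x_1$ and $x_1^2$, we find that $E_0$, $E_1$ and $(\pp G/\pp u_1)F$ belong to $\calm$.

The choice $G=u_1^2$ shows that $\calm$ is invariant under multiplication by $u_1$. Hence $u_1u_j\in\calm$, and the choice $G=u_1u_j$ shows that $\calm$ is invariant under multiplication by every $u_j$. Commuting with $\pp_1$, we get invariance under multiplication by every $\pp_1^ku_j$. Thus $\calm$ contains all polynomials, and $\calv_3=\calc_3$. This completes the proof of Lemma \ref{l3} and of Theorem~\ref{t3}.\epf

\section{Periodic flows in a plane domain}

For $d=2$, system \eqref{e1.1} has a global attractor which is compact in $V$ (see \cite{T}). This allows us to extend the finiteness theorem of \cite{FT} to time-periodic flows. For a hyperbolic equilibrium $u$, let ${\rm ind}\,u$ be the number of eigenvalues of $\cala(u)$ with negative real part, counted with algebraic multiplicity.

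\begin{theorem}\label{t4}
Let $d=2$, and let $f$ belong to the residual set of Theorem {\rm\ref{t1}}. Then, for every $T>0$, system \eqref{e1.1} has finitely many equilibria and finitely many periodic orbits of least period at most $T$. If a connecting orbit goes from an equilibrium $u_-$ to an equilibrium $u_+$, then ${\rm ind}\,u_->{\rm ind}\,u_+$. In particular, there is no homoclinic loop and no heteroclinic cycle among the equilibria.
\end{theorem}

\pf Suppose that there are infinitely many distinct critical elements $u_n$ of the stated kind. Each of them has a period $T_n\in[T,2T]$, not necessarily the least one. They lie in the attractor, so we may assume that $T_n$ converges and that $u_n(0)$ converges in $V$. The limit generates a critical element $\gamma$, which is hyperbolic. For large $n$, the whole orbit of $u_n$ lies in any given neighborhood of $\gamma$. Hence it coincides with $\gamma$, a contradiction.

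For an orbit from $u_-$ to $u_+$, we have $\dim E^u={\rm ind}\,u_-$ and ${\rm codim}\,E^s={\rm ind}\,u_+$. Here we use backward uniqueness for \eqref{e2.1} and its adjoint, which follows from analyticity in time. Since $E^u+E^s=V$ and $0\ne u'(0)\in E^u\cap E^s$, the inequality follows.\epf

\begin{remark}\rm
For $d=3$, Theorem \ref{t1} concerns strong solutions and does not require global regularity. In either dimension, we do not claim that the residual set is open.
\end{remark}

\end{document}
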